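# The critical velocity for a sine-Gordon kink at a point defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the threshold between transmission and capture of a slow kink for the partial differential equation $u_{tt}-u_{xx}+\sin u=\varepsilon\delta(x)\sin u$. As $\varepsilon\to0$, it is asymptotic to $2^{1/8}\pi^{1/4}\Lambda\,\varepsilon^{3/8}e^{-\sqrt{2/\varepsilon}}$, where $\Lambda>9/8$ is given by an explicit series. Faster kinks escape, and slower kinks are trapped for all time. The standard two-mode reduction underestimates the threshold by a factor of order $\varepsilon^{5/8}$.

## 1. Introduction

Consider
$$u_{tt}-u_{xx}+\sin u=\varepsilon\delta(x)\sin u,\qquad 0<\varepsilon\ll1. \tag{1}$$
Write $q(t)=u(t,0)$ and $K(x)=4\arctan e^x$. The equation is globally well posed in the energy space [MP] and conserves
$$E=E_0-2\varepsilon\sin^2\tfrac q2,\qquad E_0=\int \tfrac12u_t^2+\tfrac12u_x^2+1-\cos u .$$
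If $u$ connects $0$ to $2\pi$ and $E_0-8$ is small, the standard coercivity of the energy (see [HPW]) gives a centre $Y$ with
$$u-K(\cdot-Y)\perp K'(\cdot-Y),\qquad \|(u-K(\cdot-Y),u_t)\|_{H^1\times L^2}^2\lesssim E_0-8. \tag{2}$$
We take the Cauchy data of the free kink $K\big((x-x_0-vt)/\sqrt{1-v^2}\big)$, with $v>0$ small. Then $Y(t)$ is defined for all time. The question is whether the kink gets past the defect.

### Previous results

Malomed [Ma] predicted an exponentially small capture threshold, caused by radiation, using formal perturbation theory (see also [KM]). Fei, Kivshar and Vázquez [FKV] observed a critical velocity and reflection windows numerically. They proposed a two-mode ODE model, studied further in [GHW, GH].

For that model, Goodman and Haberman [GH] derived the critical velocity $\frac{\pi}{\sqrt2}\varepsilon e^{-\sqrt{2/\varepsilon}}$. Gomide, Guardia and Seara [GGS] proved this formula and left open whether the model approximates (1).

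For (1) itself, the rigorous results I know concern well-posedness and stationary solutions [MP]. Exponentially small splitting in a PDE was established in [GGSZ] for a different problem, that of time-periodic breathers.

### The result

Put $c_n=4^{-n}\binom{2n}{n}$ and $\gamma_n=\Gamma(2n+\frac32)/\Gamma(\frac32)$. Define $b_n,e_n$ by the formal identities
$$\Big(1-\sum_{n\ge1}b_nz^n\Big)^{-3}=\sum_{n\ge0}\gamma_ne_nz^n,\qquad (16n^2-1)b_n=\gamma_n\sum_{l=0}^nc_{n-l}e_l\quad(n\ge1). \tag{3}$$
On the right, $b_n$ occurs with coefficient $3$, so (3) determines positive numbers. We will show that
$$\Lambda=\sum_{n\ge0}e_n=1+\tfrac18+\tfrac{47}{1920}+\cdots$$
converges. Numerically, $\Lambda\approx1.17$. Set
$$v_*=2^{1/8}\pi^{1/4}\Lambda\,\varepsilon^{3/8}e^{-\sqrt{2/\varepsilon}}.$$

**Theorem.** *For every $\eta\in(0,1)$ there is $\varepsilon_0>0$ such that the following holds whenever $0<\varepsilon,v\le\varepsilon_0$ and $x_0\le-10\log(1/v)$.*

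*(a) (Transmission.) If $v\ge(1+\eta)v_*$, then $Y(t)\to+\infty$, and for all large $t$,*
$$|\dot Y(t)^2-(v^2-v_*^2)|\le\eta v_*^2+v^{5/2}.$$

*(b) (Permanent capture.) If $v\le(1-\eta)v_*$, there is $t_0$ such that $|Y(t)|\le\sqrt{2/\varepsilon}$ for all $t\ge t_0$.*

Thus the two-mode model fails at the critical scale as $\varepsilon\to0$. It gives the wrong power of $\varepsilon$, and its reflection windows have no counterpart in (1) below $(1-\eta)v_*$. A first-order (Melnikov) calculation of the radiation gives the correct power, but replaces $\Lambda$ by $1$.

The theorem does not describe the band $|v/v_*-1|<\eta$, and it does not assert that a captured kink comes to rest.

### Method and notation

A Bäcklund transformation removes the kink exactly. This lets us continue a zero-speed solution to complex time (§2) and compute its radiation (§3). Modulation then gives transmission (§5). Scattering data (§4) and Levinson's theorem show that the radiated energy never returns (§6).

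Complex time and inner equations are classical tools [KS, GGS, GGSZ]. Bäcklund transformations were used for kink stability in [AMP]. The perturbed evolution of scattering data underlies the formal theory in [KM].

Throughout, $\mu=\sqrt{\varepsilon/2}$, so that
$$v_*^2=2\sqrt\pi\Lambda^2\mu^{3/2}e^{-2/\mu}.$$
We write $[f]$ and $\{f\}$ for the jump and mean at $x=0$, $\hat f(k)=\int e^{-ikx}f\,dx$, and $\omega=\sqrt{1+k^2}$. Unlabelled norms of pairs are in $H^1\times L^2$.

## 2. The solution arriving with zero speed

**Proposition 1.** *For small $\varepsilon$, equation (1) has a solution $U$ with $E(U)=8$ and $U(0,0)=\pi$ such that $W(X,x)=U(\mu^{-1}\sinh X,x)$ satisfies, for $X\le1/10$, $l\ge0$ and $i=0,1$,*
$$|\partial_X^l\partial_x^i(W-K(x-X))|\lesssim_l\varepsilon e^{-c|x-X|},\qquad |\sin\tfrac12W(X,0)|\lesssim e^{-|X|}. \tag{4}$$

### 2.1. An exact reduction

On each half-line consider the Bäcklund relations
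$$u_x-\phi_t=2\sin\tfrac u2\cos\tfrac\phi2,\qquad u_t-\phi_x=2\cos\tfrac u2\sin\tfrac\phi2. \tag{5}$$
Write $\phi(t,0^\pm)=m\pm j$, $S=\sin\frac q2$ and $T=\cos\frac q2$. Suppose that $\phi$ solves the free sine-Gordon equation for $x\ne0$, and that
$$\begin{aligned}[\phi_x]&=-4T\cos\tfrac m2\sin\tfrac j2,\\ \dot q&=\{\phi_x\}+2T\sin\tfrac m2\cos\tfrac j2,\\ \dot j&=2S\sin\tfrac m2\sin\tfrac j2-\varepsilon ST.\end{aligned} \tag{6}$$

Define $u$ by the first equation of (5), with $u(t,0)=q$. The defect $\mathcal E$ in the second equation of (5) satisfies $\mathcal E_x=\cos\frac u2\cos\frac\phi2\,\mathcal E$. It vanishes at $0^\pm$ by (6), hence everywhere. So $u$ solves the free equation for $x\neq0$. The last line of (6) says that $[u_x]=-\varepsilon\sin q$. Therefore $u$ solves (1).

### 2.2. The half-line problem in complex time

Let $\mathcal C$ be the closed cone $|\arg z|\le\pi/4$. For a large constant $\rho$, put
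$$D=\mathbb C\setminus\bigcup_\pm(\pm i/\mu-\rho+\mathcal C),\qquad d(t)=\min_\pm|t\mp i/\mu|,\qquad a=(\mu^2+\mu/d)^{1/2}.$$
Then $D-\mathcal C\subset D$. On $D$ we have $d\gtrsim\rho$, and $d(t-z)\gtrsim d(t)+z$ for $z\ge0$.

A *weight* $w$ is a finite sum of products of powers of $\mu,a,d$. It satisfies $w(t-z)\lesssim(1+|z|)^Nw(t)$ for $z\in\mathcal C$. For holomorphic $f$ on $D$, let $\|f\|_w=\sup|f|/w$.

For $\zeta$ outside $\Sigma=\{|\arg\zeta|<\pi/3\}\cup\{|\zeta|<1/2\}$,
$$(\partial_t-\zeta)^{-1}f(t)=\int_0^{e^{\pm i\pi/4}\infty}e^{\zeta z}f(t-z)\,dz,$$
where the sign is that of $\operatorname{Im}\zeta$. This operator has norm $O(1/|\zeta|)$ for each weight, uniformly in $\mu$ and $\rho$. So $\partial_t$ has a holomorphic functional calculus.

On $\overline\Sigma$ we have $\operatorname{Re}\sqrt{1+\zeta^2}\gtrsim1+|\zeta|$ and $\sqrt{1+\zeta^2}-\zeta=O(1/|\zeta|)$. For $\kappa=\sqrt{1+\partial_t^2}$ it follows that $\kappa^{-1}$ and $\partial_t\kappa^{-1}$ are bounded, and that $\|e^{-\kappa x}\|\lesssim e^{-3cx}$ for $x\ge0$ and some small $c>0$. Since $\kappa-1=(\kappa+1)^{-1}\partial_t^2$,
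$$\|(\kappa-1)f\|_w\lesssim\min(\|\dot f\|_w,\|\ddot f\|_w). \tag{7}$$

**Lemma 2.** *Suppose $|f|\lesssim a$ and $|\dot f|\lesssim w\lesssim a$. For small $\mu$, the free equation has a solution $\phi$ on $D\times(0,\infty)$, depending holomorphically on $f$, with $\phi(t,0)=f$. With $\Phi=4\arctan(e^{-x}\tan\frac f4)$, it satisfies*
$$|\phi|\lesssim ae^{-cx},\qquad|\phi-\Phi|\lesssim we^{-cx},$$
$$N(f):=\phi_x(t,0)+2\sin\tfrac f2=-(\kappa-1)f+N_3(f),\qquad |N_3(f)|\lesssim a^2w.$$

*Proof.* Since $a^2\lesssim\mu$, the equation
$$\phi(x)=e^{-\kappa x}f+\int_0^\infty\frac{e^{-\kappa|x-y|}-e^{-\kappa(x+y)}}{2\kappa}(\phi-\sin\phi)(y)\,dy$$
is a contraction in the norm $\sup_xe^{cx}\|\phi(x)\|_a$.

The static profile $\Phi$ solves the same equation with $\kappa$ replaced by $1$. We have
$$e^{-\kappa x}-e^{-x}=-\int_0^xe^{-\kappa(x-y)}e^{-y}dy\,(\kappa-1),\qquad\kappa^{-1}-1=-\kappa^{-1}(\kappa-1).$$
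By (7), $\Phi$ therefore solves the true equation up to $O(we^{-cx})$. This bounds $\phi-\Phi$. Finally,
$$\phi_x(0)=-\kappa f+\int_0^\infty e^{-\kappa y}(\phi-\sin\phi)\,dy.$$
Subtract the corresponding formula for $\Phi_x(0)=-2\sin\frac f2$. ∎

### 2.3. Solving the boundary equations

Apply Lemma 2 on both half-lines, reflecting $x$ on the left. Put
$$s=\cot\tfrac q2,\qquad A=2\sin\tfrac m2\cos\tfrac j2,\qquad B=2\cos\tfrac m2\sin\tfrac j2,$$
$$N_{e},N_o=\tfrac12\big(N(m+j)\pm N(m-j)\big).$$
Then $S=(1+s^2)^{-1/2}$ and $T=sS$, and (6) becomes
$$\begin{aligned}A-TB&=N_e,\\ \dot j&=ST(B\tan\tfrac j2-\varepsilon)+S(A-TB)\tan\tfrac j2,\\ \dot s&=\tfrac12B-\tfrac12S^{-2}\big(N_o+T(A-TB)\big).\end{aligned} \tag{8}$$

Let $j_0=2\arcsin\mu$ and $\mathfrak e=a^4/\mu^2=(\mu+1/d)^2$. We look for
$$s=\mu t+\sigma,\qquad j=j_0+\iota,\qquad m=\bar m+p,\qquad\bar m=2\arctan(T\tan\tfrac j2),$$
with $\sigma(0)=0$, in the ball
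$$\|\dot\sigma\|_{\mu\mathfrak e}+\|\iota\|_{\mu/d^2}+\|\dot\iota\|_{\mu/d^3}+\|p\|_{a/d^2}+\|\dot p\|_{a/d^2}<R. \tag{9}$$
We choose $R$ large, then $\rho$ large, then $\mu$ small. In this subsection, constants are independent of $R$ unless indicated. A subscript $0$ means $\sigma=\iota=0$.

Integrate $\dot\sigma$ from $0$ to $-2(1/\mu+|t|)$, then vertically, then horizontally to $t$. This gives $|\sigma|\lesssim R\mathfrak e\mu d$. Since $|1+\mu^2t^2|\asymp(ad)^2$, we obtain
$$S=S_0(1+O(R\mathfrak e)),\qquad |S|\asymp\frac1{ad},\qquad |T|\lesssim\frac a\mu,\qquad |m|+|j|\lesssim a,$$
and $ST=S_0T_0+O(R\mathfrak e/(\mu d))$. Using $\dot T=S^3\dot s$, we also get
$$|\dot{\bar m}_0|\lesssim\frac{\mu^2}{(ad)^3},\qquad|\ddot{\bar m}_0|\lesssim\frac a{d^2},\qquad|\dot{\bar m}-\dot{\bar m}_0|\lesssim\frac{Ra}{d^3}.$$
Lemma 2 applies with $w=\mu^2/(ad)^3+a/d^2$ and gives $N_3=O_R(\mu a/d^2)$.

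*The equation for $p$.* The quantity $A-TB$ vanishes at $p=0$ and equals $p(1+O(a^2))$. The first line of (8) reads
$$p=\kappa^{-1}\big(-(\kappa-1)\bar m+O_R(\mu a/d^2)\big).$$
By (7), the right side and its derivative are $O(a/d^2)$.

*The equation for $\iota$.* We have $\cos\frac{\bar m}2/\cos\frac j2=(1-S^2\sin^2\frac j2)^{-1/2}$. Hence $B\tan\frac j2-\varepsilon=2\mu\iota+O(\mu^2/d^2)$, and the second line of (8) reads
$$\dot\iota-\frac{2\mu^2t}{1+\mu^2t^2}\,\iota=F,\qquad|F|\lesssim(1+\|p\|_{a/d^2})\frac\mu{d^3}.$$
We invert it by $\iota=S_0^{-2}\int_{-\infty}^tS_0^2F$, along horizontal rays. The resulting $\iota$ has norm $\lesssim1+\|p\|_{a/d^2}$ in (9).

*The equation for $\sigma$.* We have $B/2-\mu=O(|\iota|+\mu a^2)$ and $N_o/S^2=O_R(a^4)$. The third line of (8) gives
$$\|\dot\sigma\|_{\mu\mathfrak e}\lesssim1+\|\iota\|_{\mu/d^2}+\|p\|_{a/d^2}.$$

Update $p,\iota,\sigma$ in this order, using the new values at each step. This is a holomorphic map from the ball (9) into a ball whose radius is independent of $R$. For large $R$, Cauchy's estimate makes it a contraction on the smaller ball. Its fixed point solves (8), and by uniqueness it is real for real $t$. From now on $R$ and $\rho$ are fixed.

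### 2.4. Proof of Proposition 1

Define $U$ as in §2.1. Take complex $X$ within $1/10$ of $(-\infty,1/10]$, and $t=\mu^{-1}\sinh X$. There $a\asymp\mu$ and $d\asymp e^{|X|}/\mu$. The bounds above, with Cauchy's estimate, give
$$|\phi|\lesssim\mu e^{-c|x|},\qquad|\phi_t|\lesssim\mu^2e^{-|X|-c|x|},\qquad|q-K(-X)|\lesssim\mu^2e^{-|X|}.$$
The function $z=U-K(x-X)$ satisfies
$$z_x+\tanh(x-X)z=\phi_t+O\big((|\operatorname{sech}(x-X)|+|z|)|\phi|^2+|z|^2\big).$$

Let $\varpi=e^{-|x-X|}$ for $x$ between $0$ and $\operatorname{Re}X$, and $\varpi=e^{-c|x-X|}$ elsewhere. The operator
$$F\mapsto\operatorname{sech}(x-X)\int_0^x\cosh(y-X)F(y)\,dy$$
sends functions bounded by $e^{-|X|-c|x|}$, $\varpi e^{-c|x|}$ or $\varpi^2$ to $O(\varpi)$. By contraction, $|z|+|z_x|\lesssim\mu^2\varpi$. Cauchy's estimate in $X$ gives (4).

Finally, $E_0=8+\frac12\|U_t\|_2^2+\frac12\|U_x-2\sin\frac U2\|_2^2$. Letting $t\to-\infty$ and using (4) and (5), we get $E(U)=8$. ∎

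## 3. The exponentially small splitting

The solution $\tilde U(t,x)=2\pi-U(-t,-x)$ leaves with zero speed. It corresponds to $\tilde\phi(t,x)=-\phi(-t,-x)$. Write $\Delta f=f-\tilde f$ for any quantity $f$.

**Proposition 3.** *The series for $\Lambda$ converges. Define $g$ by*
$$\hat g(k)=4\Lambda\sqrt{2\pi\mu}\,e^{-1/\mu-k^2/(2\mu)},$$
*so that $\|g\|_2^2=8v_*^2$ and $\|g\|_\infty=o(v_*)$. At $t=0$,*
$$\|(\Delta U,\ \Delta U_t-g\tanh x)\|=o(v_*)\qquad(\varepsilon\to0).$$

### 3.1. An elliptic estimate

Restrict to $t=iy$ with $d=1/\mu-|y|\ge\rho_1$, where $\rho_1\ge2\rho$ is a large constant. Here $a^2\asymp\mu/d$. By symmetry, $\Delta q=\Delta j=0$ at $y=0$. Subtracting the equations gives
$$(1-\partial_x^2-\partial_y^2)\Delta\phi=O(a^2e^{-c|x|})\Delta\phi\qquad(x\neq0)$$
and
$$\begin{aligned}|[\Delta\phi_x]|&\lesssim a^2|\Delta m|+|\Delta j|/(ad)+a|\Delta q|,\\ |\Delta\dot q-\{\Delta\phi_x\}|&\lesssim|\Delta m|/(ad)+a^2|\Delta j|+|\Delta q|/d,\\ |\Delta\dot j|&\lesssim a|\Delta m|+|\Delta j|/d+a^2|\Delta q|.\end{aligned} \tag{10}$$
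Let $Z_1,Z_2$ be the smallest constants such that
$$|\Delta\phi|\le Z_1ae^{-d},\qquad d|\Delta q|+a^{-2}(|\Delta j|+|\Delta\dot j|)\le Z_2e^{-d}.$$
We claim that both are bounded as $\mu\to0$.

On $\rho_1\le d\le\rho_1+1$, §2 gives these inequalities with a constant $C_{\rho_1}$. Let $\chi(y)$ be a smooth cutoff vanishing for $d\le\rho_1$ and equal to $1$ for $d\ge\rho_1+1$. Then
$$\chi\Delta\phi=G*F,\qquad G(x,y)=\frac1{2\pi}K_0\big(\sqrt{x^2+y^2}\big),$$
$$F=F_b-\chi[\Delta\phi_x]\,\delta(x)-2\chi\Delta j\,\delta'(x).$$
Here $K_0$ is the modified Bessel function, and $F_b$ contains the bulk and cutoff terms. With $h(y)=\sqrt\mu\,d^{-3/2}e^{-d}$,
$$e^{c|x|}|F_b|+|\chi[\Delta\phi_x]|+|\chi\Delta j|+|\partial_y(\chi\Delta j)|\lesssim(C_{\rho_1}+Z_1+Z_2)h. \tag{11}$$

We have $G\lesssim|y|^{-1/2}e^{-|y|}$. The same bound holds for $|G_x|$ after adding the Poisson kernel $|x|/(x^2+y^2)$ on $|y|\le1$. Write $d'=d(iy')$. Since $|y-y'|\ge|d-d'|$,
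$$\int_{d'\ge L}\frac{e^{-|y-y'|}}{|y-y'|^{1/2}}h(y')\,dy'\lesssim\sqrt\mu\,e^{-d}\int_L^\infty\frac{r^{-3/2}\,dr}{|d-r|^{1/2}}\lesssim L^{-1/2}ae^{-d}. \tag{12}$$
Therefore $Z_1\lesssim Z_3:=C_{\rho_1}+\rho_1^{-1/2}(Z_1+Z_2)$.

Next consider $\{\chi\Delta\phi_x\}$. The $\delta$ term contributes nothing. The bulk term is controlled using $\int|G_x|dx=2G(0,y)$. The $\delta'$ term contributes $-2(1-\partial_y^2)G(0,\cdot)*(\chi\Delta j)$. By (11) and (12),
$$\{\chi\Delta\phi_x\}=h_1+\partial_yh_2,\qquad|h_1|+|h_2|\lesssim Z_3ae^{-d}.$$
Now integrate the last two lines of (10) outward from $y=0$, using $a\lesssim1/d$. We get $Z_2\lesssim Z_3$. For large $\rho_1$ this proves the claim.

### 3.2. The profile at $t=0$

By (11), the numbers
$$\mathcal A_\mu=\mu^{-1/2}\int_0^\infty e^{d}\hat F(y,0)\,dy$$
are bounded, where the Fourier transform is taken in $x$. Pass to a subsequence along which $\mathcal A_\mu\to\mathcal A$.

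The distribution $F$ is even under $(x,y)\mapsto(-x,-y)$. Hence, at $y=0$,
$$\omega\widehat{\Delta\phi},\ \ \partial_y\widehat{\Delta\phi}\ =\ \tfrac12\int_0^\infty e^{-\omega y}\big(\hat F(y,k)\pm\hat F(y,-k)\big)dy.$$
Because $\Delta j(0)=0$,
$$|\hat F(y,k)-\hat F(y,0)|\lesssim h(y)\big(|k|/\omega+|k|\min(1,y)\big).$$
Replacing $\hat F(y,\pm k)$ by $\hat F(y,0)$ therefore makes an error in $L^2_k$ of at most
$$C\int h(y)e^{-y}y^{-1/2}dy\lesssim\mu e^{-1/\mu}.$$

Moreover, $\|e^{-(\omega-1)y}\|_{L^2_k}\lesssim y^{-1/2}+y^{-1/4}$. So the range $d\ge L$ contributes $O(L^{-1/2}\mu^{3/4}e^{-1/\mu})$. For bounded $d$, we have $e^{-(\omega-1)y}=e^{-k^2/(2\mu)}+o(\mu^{1/4})$ in $L^2_k$. Thus, up to $o(\mu^{3/4}e^{-1/\mu})$ in $L^2$,
$$\widehat{\Delta\phi}=\mathcal A\sqrt\mu\,e^{-1/\mu-k^2/(2\mu)},\qquad\Delta\phi_x=\Delta\phi_t=0\qquad(t=0). \tag{13}$$

At $t=0$, the relations (5) give
$$(\partial_x+\tanh x)\Delta U=\Delta\phi_t+O(\mu)(|\Delta U|+|\Delta\phi|),\qquad\Delta U|_{x=0}=0,$$
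$$\Delta U_t=(\partial_x-\tanh x)\Delta\phi+O(\mu)(|\Delta U|+|\Delta\phi|).$$
The inverse of $\partial_x+\tanh x$ with this boundary condition is bounded from $L^2$ to $H^1$. So Proposition 3 follows once we show that $\mathcal A=-4\sqrt{2\pi}\,\Lambda$ for every subsequence.

To identify $\mathcal A$, evaluate $\Delta m=\{G*F\}$ at $d=r$. First let $\mu\to0$, which removes the contribution of $y'<0$. Then let $r\to\infty$. We have $G(x',r-d')/G(0,r)\to e^{d'}$ locally uniformly, and (11) and (12) control the tails. Along a further subsequence,
$$\lim_{\mu\to0}\frac{\Delta m}{\sqrt{2\mu}}=(\mathcal A+o(1))\frac{e^{-r}}{4\sqrt{\pi r}}\qquad(r\to\infty). \tag{14}$$

### 3.3. The inner equation

Put $t=i/\mu+\tau$ and $r=i\tau$. By (9) and Montel's theorem, along a subsequence
$$\frac1{\sqrt{2\mu}\,S}\to\xi,\qquad\frac j{2\mu}\to J,\qquad\frac m{\sqrt{2\mu}}\to M$$
on $D_\infty=\mathbb C\setminus(-\rho+\mathcal C)$. Here $\xi-r^{1/2}=O(|\tau|^{-3/2})$, and the derivative of this difference is $O(|\tau|^{-5/2})$.

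Write the first line of (8) as $m=\kappa^{-1}(Tj+O(a^3))$. The operator $\kappa^{-1}$ is an average of translations against a measure with finite moments, so dominated convergence applies. Since $s\to i$, the limit of (8) is
$$M=\kappa^{-1}(iJ/\xi),\qquad\dot J=\frac{MJ}{2\xi}-\frac i{2\xi^2},\qquad\dot\xi=\frac M2.$$
These give $\partial_\tau(J/\xi)=-i/(2\xi^3)$, and hence
$$\ddot\xi=\tfrac14\kappa^{-1}\xi^{-3}. \tag{15}$$

The solution with the stated asymptotics is unique. Indeed, let $z$ be the difference of two such solutions, and let
$$\|z\|=\sup_{D_\infty-L}\big(|\tau|^{3/2}|z|+|\tau|^{5/2}|\dot z|\big).$$
By (7), $\ddot z-\frac34\tau^{-2}z=O(|\tau|^{-9/2})\|z\|$. Variation of constants from $-\infty$, with the solutions $\tau^{3/2}$ and $\tau^{-1/2}$, gives $\|z\|\lesssim\|z\|/L$. So $z=0$.

Let $\Xi(r)=\xi/r^{1/2}$. Equation (15) is invariant under conjugation and under $\xi\mapsto i\xi$. Uniqueness therefore gives $\Xi(-\bar r)=\overline{\Xi(r)}$. The corresponding function for $\tilde U$ is thus $\overline{\Xi(\bar r)}=\Xi(-r)$. Since $M=2i\,\partial_r\xi$, integrating (14) from $+\infty$ gives
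$$\Xi(r)-\Xi(-r)=\frac{i\mathcal A+o(1)}{8\sqrt\pi}\,\frac{e^{-r}}r\qquad(r\to+\infty).$$

For $|r|>2\rho$, consider the bounded even function equal to $\Xi(r)$ below the real axis and to $\Xi(-r)$ above it. Subtract
$$\frac1{2\pi i}\int_{2\rho}^\infty\big(\Xi(-x)-\Xi(x)\big)\Big(\frac1{x-r}+\frac1{x+r}\Big)dx.$$
This removes its jumps and leaves a function holomorphic at infinity. Expanding the kernel, we find an asymptotic series $\Xi\sim1-\sum b_nr^{-2n}$ in the lower half-plane, with
$$\frac{b_n}{(2n-2)!}\to-\frac{\mathcal A}{8\pi^{3/2}}. \tag{16}$$

For every $n$, we have $\kappa^{-1}=\sum_{l<n}c_l\partial_r^{2l}+P_n\partial_r^{2n}$ with $P_n$ bounded. So the series solves (15) formally. Comparing the coefficients of $r^{-2n-3/2}$ gives exactly (3).

By Stirling's formula, $c_n\gamma_n\sim\frac{2\sqrt2}\pi(2n)!$. Hence (3) and (16) give
$$\frac1{c_n}\sum_{l\le n}c_{n-l}e_l\to-\frac{\mathcal A}{4\sqrt{2\pi}}.$$
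Since $\sum c_nz^n=(1-z)^{-1/2}$ diverges at $z=1$, the sum $\sum e_lz^l$ tends to the same limit as $z\uparrow1$. The $e_l$ are positive, so $\Lambda$ is finite and $\mathcal A=-4\sqrt{2\pi}\,\Lambda$. This proves Proposition 3. ∎

## 4. Scattering data

Let $k=\frac12(\lambda-\lambda^{-1})$ and $\omega=\frac12(\lambda+\lambda^{-1})$. The Lax pair of the free equation is $\psi_x=\mathsf A\psi$, $\psi_t=\mathsf B\psi$, where
$$\mathsf A=\frac12\begin{pmatrix}-ik\cos\frac u2&-\omega\sin\frac u2-\frac i2u_t\\ \omega\sin\frac u2-\frac i2u_t&ik\cos\frac u2\end{pmatrix}$$
and $\mathsf B$ is obtained by exchanging $k\leftrightarrow\omega$ and replacing $u_t$ by $u_x$. Define the Jost solutions by
$$\psi_-\sim e^{-ikx/2}\tbinom10\ \text{ at }-\infty,\qquad\psi_+\sim e^{ikx/2}\tbinom10,\quad\psi_+^*\sim e^{-ikx/2}\tbinom01\ \text{ at }+\infty.$$
Put $\mathsf a=\det(\psi_-,\psi_+)$, $\mathsf b=\det(\psi_-,\psi_+^*)$ and $\mathsf r=\mathsf b/\mathsf a$.

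The function $\mathsf a$ is holomorphic for $\operatorname{Im}\lambda>0$. For exponentially localized data, $\mathsf a$ and $\mathsf b$ are also holomorphic near $\lambda=1$, where we use $k$ as the variable. For real $k$, $|\mathsf a|^2+|\mathsf b|^2=1$. For the static kink, substitution gives
$$\psi_-=e^{-ikx/2}\Big(\cos\tfrac K4,\ \tfrac{1+ik}\omega\sin\tfrac K4\Big),\qquad\mathsf a=-\frac{1+ik}\omega=-i\,\frac{\lambda-i}{\lambda+i}. \tag{17}$$

**(S1) Bounds.** For $\operatorname{Im}\lambda\ge0$ we have $|\operatorname{Im}\omega|\le\operatorname{Im}k$. So the Hermitian parts of $\mathsf A$ and $\mathsf B$ have norm at most $\frac12\operatorname{Im}k$. Hence $|e^{\pm ikx/2}\psi_\mp|\le1$ and $|\mathsf a|\le1$.

**(S2) Dependence on the data.** Let $z=(u-K(\cdot-Y),u_t)$ and $\delta=\operatorname{Im}k$, with $k$ bounded. For $\delta>0$ and $\|z\|\le\sqrt\delta$, the functions $e^{\pm ikx/2}\psi_\mp\in L^\infty$ are analytic in $z$, with Lipschitz constant $O(\delta^{-1/2})$. They are also Lipschitz on bounded sets of $z\in L^1\times L^1$, uniformly in $\delta\ge0$.

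To see this, conjugate by the rotation through the angle $K(x-Y)/4$. The normalized equation becomes
$$f'=(\operatorname{diag}(0,ik)+B_1+B_2)f,$$
with $B_1\in L^1$, $B_2$ off-diagonal, and $\|B_2\|_2\lesssim\|z\|$. In the norm $\|f\|_\infty+\sqrt\delta\|f_2\|_2$, the Volterra operator is $O(\|B_1\|_1+\delta^{-1/2}\|B_2\|_2)$. Split the line into boundedly many intervals on which this is small. In the $L^1$ case take $B_2=0$ and use the sup norm.

**(S3) Evolution.** On its own half-line, each Jost solution evolves freely:
$$\partial_t\psi_\mp=(\mathsf B\pm\tfrac{i\omega}2)\psi_\mp,\qquad\partial_t\psi_+^*=(\mathsf B+\tfrac{i\omega}2)\psi_+^*.$$
Also $[\mathsf B]=-\frac{\varepsilon\sin q}{4i}\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

Let $\mathsf N_\pm$ be the propagators of $\mathsf B(0^\pm)$ from $t$ to $t'$. Evaluate everything at $x=0$, and put $\psi'=\mathsf N_+^{-1}\mathsf N_-\psi_-(t)$. Using $\psi_-=\mathsf b\psi_+-\mathsf a\psi_+^*$, we find $\mathsf a(t')=\det(\psi',\psi_+(t))$ and
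$$e^{-i\omega t'}\mathsf r(t')-e^{-i\omega t}\mathsf r(t)=e^{-i\omega t}\frac{\det(\psi_-(t),\psi')}{\mathsf a(t)\mathsf a(t')}. \tag{18}$$
By (S1), this determinant is bounded for $|t'-t|\le1$. Letting $t'\to t$ gives
$$|\dot{\mathsf a}|\le\varepsilon|\psi_-||\psi_+|,\qquad\partial_t(e^{-i\omega t}\mathsf r)=e^{-i\omega t}\mathsf G(u),\qquad\mathsf G=\frac{\varepsilon\sin q}{4i}\,\frac{\psi_{-,1}^2-\psi_{-,2}^2}{\mathsf a^2}. \tag{19}$$

**(S4) Rapidity.** Near a static kink, $\mathsf a$ has a simple zero $\lambda=ie^{-\theta}$ near $i$. The symmetry $\lambda\mapsto-\bar\lambda$ makes $\theta$ real. For a free kink of speed $v$, Lorentz covariance gives $\theta=\operatorname{artanh}v$.

At $\lambda=i$, (17) gives $\psi_{-,1}^2=\frac12\operatorname{sech}x$ and $\psi_{-,2}=0$. First-order perturbation theory, and differentiation of the orthogonality condition in (2), give
$$\theta=-\tfrac18\langle u_t,K'(\cdot-Y)\rangle+O(\|z\|^2)=\dot Y+O(\|z\|^2). \tag{20}$$

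At the zero, $\psi_-$ and $\psi_+$ are proportional, their normalized values at $x=Y$ are of size one, and $\operatorname{Im}k\ge1$. So (S1) gives $|\psi_-(0)||\psi_+(0)|\lesssim e^{-|Y|}$. By (19),
$$|\dot\theta|\lesssim\varepsilon e^{-|Y|}. \tag{21}$$

**(S5) Energy.** We use the classical trace formula [FT, Part II, Ch. II]. For generic Schwartz perturbations of a kink, with $\lambda_j$ the zeros of $\mathsf a$ in the upper half-plane,
$$E_0=8\sum_j\operatorname{Im}k(\lambda_j)+\frac4\pi\int_{\mathbb R}\log|\mathsf a|^{-2}\,dk.$$
By approximation, (S2) and Fatou's lemma, near a static kink we have $\mathcal R:=E_0-8\cosh\theta\ge0$. If $z$ is also integrable, then
$$E_0\ge8+\frac4\pi\int_{\mathbb R}|\mathsf b|^2dk. \tag{22}$$

The smooth nonnegative function $\mathcal R$ vanishes on the two-dimensional manifold of free kinks. By (20), its Hessian at $(K,0)$ is
$$\langle(-\partial_x^2+\cos K)z_1,z_1\rangle+\|z_2\|_2^2-\tfrac18\langle z_2,K'\rangle^2.$$
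This is coercive transversally to that manifold. Therefore
$$\operatorname{dist}\big((u,u_t),\text{free kinks}\big)^2\lesssim\mathcal R. \tag{23}$$

## 5. Passage through the defect

Put $\ell=10\log(1/v)$. Our solution has $E=8+4v^2+O(v^4)$. From now on, constants may depend on $\eta$, and $o(1)$ refers to $\varepsilon_0\to0$.

### 5.1. Radiation relative to the zero-speed solution

Let $V(X)=\mu\operatorname{sech}X$, and let $\mathcal U$ be the potential energy, including the defect. Proposition 1 says that
$$V^2W_{XX}+VV'W_X+\mathcal U'(W)=0,\qquad\tfrac12\mathfrak mV^2+\mathcal U(W)=8,$$
where $\mathfrak m=\|W_X\|_2^2=8+O(\varepsilon)$.

While $Y\le1/20$, write $u=W(X(t))+w$ with $w\perp W_X$. Define
$$Q=\tfrac12\|w_t\|_2^2+\mathcal U(W+w)-\mathcal U(W)-\mathcal U'(W)w\asymp\|(w,w_t)\|^2,$$
$$n=\sqrt Q+v^2,\qquad\nu=\sqrt{v^2+V^2},\qquad\alpha=\ddot X-VV',\qquad\beta=\dot X^2-V^2,\qquad b=\langle W_{XX},w\rangle.$$
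Since $\langle w_t,W_X\rangle=-\dot Xb$, conservation of energy reads
$$(\tfrac12\mathfrak m-b)\beta=E-8-Q+2V^2b. \tag{24}$$
Because $Q\ge0$ and $\beta\ge-V^2$, this implies $|\dot X|+n\lesssim\nu$ and $|\beta|\lesssim v^2+\nu n$.

Everything in this subsection also applies to $\tilde W(X,x)=2\pi-W(-X,-x)$ while $Y\ge-1/20$.

**Lemma 4.** *Consider a time interval on which $\dot X\gtrsim\nu$ and $X$ varies by at most $L\ge1$. For any $t,t'$ in it,*
$$\sqrt{Q(t)}\le e^{C(\mu+(\varepsilon+v)L)}\big(\sqrt{Q(t')}+Cv^2L\big).$$

*Proof.* The equation for $w$ is
$$w_{tt}+\mathcal U'(W+w)-\mathcal U'(W)=-\alpha W_X-\beta W_{XX}.$$
Pair it with $W_X$, and differentiate the orthogonality condition twice. By (4), $\langle W_{XX},W_X\rangle=O(\varepsilon)$ and $\|\mathcal U''(W)W_X\|_{H^{-1}}=O(\varepsilon)$. This gives $|\alpha|\lesssim(\varepsilon+\nu)n$.

Put
$$\Pi=\langle\mathcal U'(W+w)-\mathcal U'(W)-\mathcal U''(W)w,\,W_X\rangle,\qquad P=\int w_tw_x,\qquad P_s=\int\operatorname{sgn}(x)w_tw_x.$$
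Use $\dot\beta=2\dot X\alpha$, $W_x+W_X=O(\varepsilon)$ and $[w_x]=O(\varepsilon n)$. Integration by parts gives
$$\begin{aligned}\tfrac d{dt}(Q+\beta b)&=\dot X\big(\Pi+3\alpha b+\beta\langle W_{XXX},w\rangle\big),\\ \dot P&=-\Pi+O\big(\varepsilon n^2+\varepsilon n|\{w_x\}|+(|\alpha|+|\beta|)n\big),\\ \dot P_s&=-\tfrac12\textstyle\sum_\pm(w_t^2+w_x^2)(0^\pm)+O(n^2).\end{aligned}$$
The traces exist in $L^2_{\rm loc}(dt)$, and the identities hold at energy regularity, because $w_t\pm w_x$ solve transport equations with $L^2$ sources on each half-line.

For a large constant $C_1$, set
$$Q_\pm=Q+\beta b+\dot XP\pm\varepsilon\nu P_s+C_1v^4.$$
Then $Q_\pm\asymp n^2$ and $\sqrt{Q_\pm}=(1+O(\nu))\sqrt Q+O(v^2)$. In $\dot Q_\pm$ the terms containing $\Pi$ cancel. The boundary term from $P_s$ absorbs $\varepsilon\nu n|\{w_x\}|$. Thus
$$\pm\tfrac d{dt}\sqrt{Q_\pm}\le C\nu(\varepsilon+\nu)\sqrt{Q_\pm}+C\nu v^2.$$
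Apply Gronwall's inequality forward to $Q_+$ and backward to $Q_-$, using $\nu\,dt\lesssim dX$ and $\int V\,dX\lesssim\mu$. ∎

We also need the shape of $W$ far from the defect. Let $Y_X$ be the centre of $W(X)$. By (2), (4) and $E(U)=8$, the difference $W-K(\cdot-Y_X)$ is $O(e^{-|X|})$ in $H^1$. Its second $X$-derivative is bounded, so its first is $O(e^{-|X|/2})$. Hence, for $|X|=\ell+O(1)$,
$$W=K(\cdot-Y_X)+O(v^5),\qquad W_X=-\sqrt{\mathfrak m/8}\,K'(\cdot-Y_X)+O(v^5). \tag{25}$$

### 5.2. Approach

While $|Y|\ge\ell-1$, (2) gives $\sin^2\frac q2\lesssim e^{-2|Y|}+E_0-8$. Hence $E_0-8\lesssim v^2$ and $\dot Y=\theta+O(v^2)$.

By (21) and a continuity argument, $Y$ increases with speed $v+O(v^2)$ until it reaches $-\ell$ at a time $t_1$. On this interval $|\theta-\theta(0)|\lesssim\varepsilon e^{-|Y|}/v$. Conservation of energy and (23) then give $\mathcal R\lesssim\varepsilon e^{-|Y|}+\varepsilon\mathcal R$. Therefore
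$$\operatorname{dist}\big((u,u_t),\text{free kinks}\big)\lesssim e^{-|Y|/2}\qquad(0\le t\le t_1). \tag{26}$$

Up to $O(\nu\|w\|_2)$, the function $w_t$ is the projection of $u_t$ orthogonal to $W_X$. So (25) and (26) give $n(t_1)\lesssim v^2$.

As long as $n\le v^{7/4}$, (24) gives $\dot X\asymp\nu$. Lemma 4 then improves this bound to $n\lesssim\ell\,v^{2-C(\varepsilon+v)}$. Hence $X$ reaches $0$ at a time $t_0$, with
$$t_0-t_1\lesssim\ell/v,\qquad n(t_0)\le v^{7/4},\qquad|\dot X(t_0)-\mu|\lesssim v. \tag{27}$$

### 5.3. Changing the reference solution

At $t_0$ we have
$$u=\tilde W(0)+\Delta U+w,\qquad u_t=\dot X\tilde W_X(0)+(\dot X/\mu)\Delta U_t+w_t.$$
From now on we decompose $u$ relative to $\tilde W$.

By Proposition 3, the new $X$ and $\|w\|_{H^1}$ are $o(v_*)+O(v^{7/4})$. The function $g\tanh x$ is orthogonal to $K'$. Also $v_*v/\mu=o(v_*)+O(v^2)$, as one sees by separating the cases $v\le\mu^2$ and $v>\mu^2$. So the new $w_t$ equals $g\tanh x+o(v_*)+O(v^{7/4})$ in $L^2$, and
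$$\sqrt Q=2v_*(1+o(1))+O(v^{7/4}). \tag{28}$$

### 5.4. Proof of (a)

If $v\ge(1+\eta)v_*$, then $\ell\lesssim1/\mu$, so $(\varepsilon+v)\ell=o(1)$. As long as (28) holds, (24) gives
$$\dot X^2=(1+o(1))V^2+v^2-v_*^2+o(v^2)\gtrsim\nu^2.$$
By Lemma 4 and continuity, (28) persists until $X=\ell$. At that time (20), (24) and (25) give $\theta>0$ and
$$\theta^2=\tfrac{\mathfrak m}8\dot X^2+O(v^3)=v^2-v_*^2(1+o(1))+O(v^{11/4}).$$
In particular $\theta\gtrsim v$. As in §5.2, (21) shows that $\theta$ changes by $O(v^9)$ over all later time, and that $\dot Y=\theta+O(v^2)$. This proves (a). ∎

## 6. Permanent capture

Assume $v\le(1-\eta)v_*$. We show that the continuous spectrum keeps the energy $4v_*^2(1-o(1))$ at all later times.

### 6.1. Two comparison estimates

First,
$$\|(u,u_t)(t_0)-(U,U_t)(0)\|_{L^1\times L^1}\lesssim v^{6/5}. \tag{29}$$
By (24) and (27), this difference is $O(v^{7/4})$ in the energy norm. Cauchy–Schwarz then handles the region $|x|\le2v^{-11/10}$.

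For $L\ge v^{-11/10}$, the energy of $u(t_0)$ in $|x|\ge2L$ is $O(e^{-cvL})$. Indeed, if $L\le t_0$, it is at most the energy of $u(t_0-L)$ in $|x|\ge L$, and (26) applies with $|Y|\asymp vL$. If $L>t_0$, then $u(t_0)$ equals the free kink in that region. Summing over dyadic $L$, and using (4) for $U$, proves (29).

Now translate time so that $t_0=0$. The second estimate is
$$\|(u,u_t)(t)-(\tilde U,\tilde U_t)(t)\|\lesssim v_*(1+\mu t)\qquad(0\le t\le\mu^{-3}). \tag{30}$$
As long as $V\gtrsim\mu^3$ and $n\lesssim v_*$, (24) gives $\dot X/V=1+O(v_*)$. Then Lemma 4, with $L\lesssim\log(1/\mu)$, preserves (28). Integrating gives $\mu^{-1}\sinh X=t+O(v_*(t+1/\mu))$. This closes the continuity argument. Since $\|\partial_t(\tilde U,\tilde U_t)\|\lesssim\mu$, we obtain (30).

### 6.2. A lemma on holomorphic functions

**Lemma 5.** *Let $I$ be a compact interval, and let $f_n$ and $f$ be holomorphic near $I+i[0,1]$. Suppose that $\log|f_n(x+iy)|\le Cy^{-N}$, and that $f_n\to f$ locally uniformly in the interior. Then $\liminf\int_I|f_n|^2\ge\int_I|f|^2$.*

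*Proof.* Pass to a subsequence realizing the lower limit, which we may assume finite, with $f_n|_I\rightharpoonup f_\infty$ in $L^2$. Let $h_n$ be the Cauchy integral of $f_n|_I$. The functions $f_n-h_n$ above $I$ and $-h_n$ below $I$ continue each other holomorphically.

Levinson's theorem [Le] states that holomorphic functions on a rectangle bounded by $M(|y|)$ form a normal family, provided $M\ge e$ is decreasing and $\int_0\log\log M<\infty$. It applies to these glued functions. Their limit is therefore holomorphic across the interior of $I$. The Plemelj formula gives $f_\infty=f$, and weak lower semicontinuity finishes the proof. ∎

### 6.3. The radiation does not return

**Proposition 6.** *Uniformly for $t\ge\mu^{-3}$,*
$$\int_{\mathbb R}|\mathsf b(t,k)|^2dk\ge(\pi-o(1))\,v_*^2.$$

*Proof.* Take any sequence of admissible parameters with $\mu\to0$, and any times $t\ge\mu^{-3}$. Fix a compact interval $I\subset(-\infty,0)$. Write
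$$k=\sqrt\mu\,\varkappa,\qquad\varkappa\in I+i[0,1],\qquad y=\operatorname{Im}\varkappa,\qquad\delta=\sqrt\mu\,y.$$
Then $-\operatorname{Im}\omega\asymp\mu y$.

By finite speed of propagation, $u(t)$ is exponentially localized for each $t$. Let $\tilde{\mathsf r}$ be the reflection coefficient of $\tilde U$. By (S2), (4) and (29), the coefficients $\mathsf a$ of $u(0)$ and $\tilde U(0)$ are $-1+o(1)$ on the closed rectangle. So
$$H=e^{-i\omega t}\mathsf b(t)-\mathsf a(t)\big(\mathsf r(0)-\tilde{\mathsf r}(0)\big),\qquad f=\frac{H+\frac i4\mathsf a(t)\hat g}{\sqrt\mu\,e^{-1/\mu}}$$
are holomorphic near it. Note that $\sqrt\mu\,e^{-1/\mu}\asymp\mu^{-1/4}v_*$.

*Step 1: the real axis.* For two potentials, differentiating $\det(\psi_-^{(1)},\psi_-^{(2)})$ in $x$ gives
$$\mathsf a_1\mathsf a_2(\mathsf r_2-\mathsf r_1)=\int\det\big(\psi_-^{(1)},(\mathsf A_2-\mathsf A_1)\psi_-^{(2)}\big)dx.$$
Apply this to $\tilde U(0)$ and $U(0)$. By (4) and Proposition 3, their difference has $L^1\times L^1$ norm $O(\mu^{-1/2}v_*)$. By (S2) and (17), both Jost solutions are $e^{-ikx/2}(\cos\frac K4,\sin\frac K4)+O(\sqrt\mu)$.

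The $O(\sqrt\mu)$ errors contribute $O(v_*)$ pointwise, which is $o(v_*)$ in $L^2(\sqrt\mu I)$. The main term is the Fourier transform of $-\frac1{4i}\tanh x\,\Delta U_t+O(|\Delta U|)$. By Plancherel's theorem, Proposition 3 and (29),
$$\mathsf r(0)-\tilde{\mathsf r}(0)=\tfrac i4\hat g+o(v_*)\quad\text{in }L^2(\sqrt\mu I).$$
Since $|\mathsf a(t)|\le1$, it follows that
$$\mu^{3/4}e^{-1/\mu}\|f\|_{L^2(I,d\varkappa)}\le\|\mathsf b(t)\|_{L^2(\sqrt\mu I)}+o(v_*). \tag{31}$$

*Step 2: the region $y\ge\mu^{1/10}$.* By (2), $u$ stays within $O(\mu)$ of a static kink for all time. So (S2) gives $\mathsf a=-1+o(1)$ and $|\mathsf G|\lesssim\varepsilon$ at all times, and likewise for $\tilde U$.

Translation by $X$ multiplies $\mathsf b$ by $e^{-ikX}$. So by (4), $\tilde{\mathsf r}(t')$ grows at most polynomially, and $e^{-i\omega t'}\tilde{\mathsf r}(t')\to0$. Then (19) gives
$$\frac H{\mathsf a(t)}=\int_0^te^{-i\omega t'}\mathsf G(u)\,dt'-\int_0^\infty e^{-i\omega t'}\mathsf G(\tilde U)\,dt'.$$
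The times $t'\ge\mu^{-3}$ contribute $O(\exp(-c\mu^{-19/10}))$. By (S2) and (30), the remaining times contribute at most
$$C\varepsilon\delta^{-1/2}v_*\int_0^\infty(1+\mu t')e^{-c\mu yt'}dt'\lesssim\mu y^{-5/2}\cdot\mu^{-1/4}v_*=o(\mu^{-1/4}v_*).$$
Thus $f=-i\sqrt{2\pi}\,\Lambda e^{-\varkappa^2/2}+o(1)$ uniformly in this region.

*Step 3: the region $0<y\le\mu^{1/10}$.* Let $\mathcal D$ be the disc with centre $k$ and radius $\delta/2$. We claim that for $p=c\delta$, with $c$ small, the mean of $|\mathsf a(t')|^{-p}$ over $\mathcal D$ is bounded uniformly in $t'$.

Indeed, $|\mathsf a|\le1$ in the upper half $\lambda$-plane, and $|\mathsf a|\ge1/2$ at $k=i/2$ by (S2). Factor out the Blaschke factors of the zeros in $\frac32\mathcal D$. By Jensen's formula there are $O(1/\delta)$ of them. By Harnack's inequality and comparison of Green's functions with their values at $k=i/2$, the remaining factor is at least $e^{-C/\delta}$ in modulus on $\mathcal D$. Hölder's inequality applied to the Blaschke factors now proves the claim.

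Partition $[0,t]$ by points $t_n$ at unit spacing, with a shorter last step if necessary. By (18),
$$|H|\lesssim1+\sum_n\frac{e^{-c\mu yt_n}}{|\mathsf a(t_n)\mathsf a(t_{n+1})|}.$$
Raise this to the power $p/2<1$ and average over $\mathcal D$. Since $|H|^{p/2}$ is subharmonic, we obtain $|H(k)|^{p/2}\lesssim1/(p\mu y)$. As $1/\mu\le y^{-10}$ here,
$$\log|f|\lesssim(\mu y)^{-2}\le y^{-22}.$$

*Conclusion.* Steps 2 and 3 verify the hypotheses of Lemma 5. Combine it with (31), and let $I$ exhaust $(-\infty,0)$:
$$\int_{k<0}|\mathsf b(t)|^2dk\ge\frac{1-o(1)}{16}\int_{k<0}|\hat g|^2dk=\Big(\frac\pi2-o(1)\Big)v_*^2.$$

Finally, apply the reflection $u\mapsto2\pi-u(t,-x)$ to $u$, $U$ and $\tilde U$ simultaneously. It preserves (1), (29), (30), the localization estimates and the formula in Proposition 3. It replaces $|\mathsf b(k)|$ by $|\mathsf b(-k)|$. So the same bound holds for $k>0$. ∎

### 6.4. Proof of (b)

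For $0\le t\le\mu^{-3}$, (30) gives $|Y|\lesssim\log(1/\mu)$. For $t\ge\mu^{-3}$, Proposition 6 and (22) give
$$2\varepsilon\sin^2\tfrac q2=E_0-E\ge(4-o(1))v_*^2-4v^2\ge2\eta v_*^2.$$
In particular $v^2\lesssim\varepsilon\sin^2\frac q2$, so $E_0-8\lesssim\varepsilon\sin^2\frac q2$. By (2),
$$|\sin\tfrac q2|\le\operatorname{sech}Y+C\sqrt\varepsilon\,|\sin\tfrac q2|.$$
Therefore $\operatorname{sech}Y\gtrsim v_*/\mu\asymp\mu^{-1/4}e^{-1/\mu}$. For small $\varepsilon$ this gives $|Y|\le1/\mu=\sqrt{2/\varepsilon}$. ∎
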